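# The critical dimension of the likelihood-ratio bootstrap, and inference under misspecification in nearly linear dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study likelihood-based confidence sets for smooth convex models with $p$ parameters, fitted to $n$ i.i.d. observations. The model may be misspecified. We show that the multiplier bootstrap of Spokoiny and Zhilova is valid for $p=o(n^{2/3})$, and that no fixed law of the multipliers extends this range. We then give a corrected bootstrap that is valid for $p\le n/(\log n)^{C}$. It estimates the law of the likelihood ratio at the minimax rate $\sqrt{p/n}$, up to logarithms. The same correction gives $\sqrt n$-consistent, asymptotically normal estimates of linear and analytic functionals of the parameter throughout this range. It uses only refits on subsamples, and needs neither sparsity nor knowledge of the design distribution.

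## 1. The problem and previous results

Let $Z_1,\dots,Z_n$ be i.i.d. Let $\ell_i(\theta)=\ell(\theta,Z_i)$, $\theta\in\mathbb R^p$, be the negative log-likelihood of a working model. Let $\hat\theta$ minimize $L=\sum_i\ell_i$, and let $\theta^*$ minimize the expected loss. The set $\{\theta:L(\theta)-L(\hat\theta)\le q\}$ covers $\theta^*$ exactly when
$$T:=L(\theta^*)-L(\hat\theta)\le q .$$

Under misspecification the law of $T$ is unknown, even asymptotically. The multiplier bootstrap draws i.i.d. weights $u_i$ with mean and variance one, independently of the data. It sets $L^\circ=\sum_i u_i\ell_i$ and uses the conditional $(1-\alpha)$-quantile $q^\circ_\alpha$ of
$$T^\circ:=L^\circ(\hat\theta)-\inf L^\circ .$$

How large may $p$ be for this method, and how large for the best possible method? The strongest previous results known to us are the following.

* **The likelihood-ratio bootstrap.** Spokoiny and Zhilova [1] bound the coverage error by $C\{(p+\log n)^3/n\}^{1/8}$. Their linearization has error $p/\sqrt n$, so improving only their Gaussian approximation cannot go beyond $p=o(\sqrt n)$.
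* **The linearized problem.** Norms of sums of independent vectors are well understood through work of Zhilova [2, 3], Fang and Koike [4], and Naumov, Samsonov, Spokoiny and Ulyanov [5]. There $p=o(n)$ suffices. The paper [5] lists misspecified likelihood confidence sets, with their nonlinear remainders, as a further problem.
* **Correctly specified models.** Portnoy [6] proved the chi-square approximation in exponential families for $p=o(n^{2/3})$. He et al. [7] found sharp thresholds for Gaussian tests. For $p\asymp n$, Sur, Chen and Candès [8] treat logistic regression with Gaussian design, and El Karoui and Purdom [9] exhibit failures of resampling in linear models.
* **Functionals.** For general Z-estimators, Lin, Su, Mou, Ding and Wainwright [10] obtain $\sqrt n$-normality for $p\ll n^{2/3}$ by the jackknife. Chang and Kuchibhotla [11] treat smooth functionals of a mean and reach $p\log^2 n=o(n)$ for least squares and precision matrices.

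## 2. Results

### Assumptions

The loss is convex in $\theta$. Write $\xi_i=\nabla\ell_i(\theta^*)$ and $H_i=\nabla^2\ell_i(\theta^*)$, and assume $E\xi_1=0$ and that $EH_1$ is positive definite. All procedures below are affine equivariant and use only differences of losses. We therefore normalize
$$\theta^*=0,\qquad EH_1=I,\qquad \ell_i(0)=0 .$$
Put $V=E\xi_1\xi_1^\top$. We assume that there are real matrices $A_i=A(Z_i)$ with $p$ columns, and a constant $K$, with the following properties.

**(A)** The loss $\ell_i$ extends holomorphically to $\{\theta\in\mathbb C^p:|A_i\theta|<1\}$. On this set, $|\nabla^2\ell_i(\theta)[v,w]|\le|A_iv|\,|A_iw|$ for all $v,w\in\mathbb C^p$.

**(M)** $V\succeq I/K$, and $\|v\cdot\xi_1\|_{L^q}+\|\,|A_1v|\,\|_{L^q}\le Kq^K$ for all unit $v\in\mathbb R^p$ and all $q\ge1$.

The multipliers have a fixed law with $u_i\ge0$ and $\|u_i\|_{L^q}\le Kq^K$. Their skewness is $\kappa=E(u_1-1)^3$.

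For least squares and logistic regression, (A) holds with $A_i=X_i^\top$, where $X_i$ is the normalized covariate. The moment bounds hold if the residual and the one-dimensional marginals of $X_i$ are sub-exponential. The coordinates of $X_i$ may be dependent, and the regression function need not belong to the model. An exponential family whose log-partition function has bounded Hessian on a complex ball of fixed radius satisfies (A) with $A_i$ a multiple of $I$. Theorem 4 replaces analyticity by finite smoothness.

Throughout,
$$\lambda=\log n,\qquad \delta=\sqrt{p/n},\qquad 2\le p\le n/\lambda^{C_0},\qquad n\ge n_0 .$$
The constants $c,C,C_0,n_0$ depend only on $K$. We fix $C_0$ last, so that $\lambda^C\delta\to0$ for every $C$ that occurs. An event is *overwhelming* if it fails with probability at most $e^{-c\lambda^3}$.

Let $d$ denote Kolmogorov distance. We write $d^\circ$ when the first law is conditional on the data and on the auxiliary draws described below.

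### The critical dimension is $n^{2/3}$

**Theorem 1.** There is a nonrandom $\Delta$ such that, overwhelmingly,
$$d^\circ(T^\circ,\,T+\Delta)\le\lambda^C\delta .$$
It satisfies
$$\Delta=2b-\kappa\beta_1/n+O(\lambda^C\delta\,p^2/n),\qquad b=(\beta_2-\beta_1)/n,$$
where $\beta_1,\beta_2$ are defined in (10), do not depend on the multipliers, and satisfy $|\beta_1|+|\beta_2|\le Cp^2$. Moreover:

(a) $\sup_\alpha|P(T\le q_\alpha^\circ)-(1-\alpha)|\le Cp^{3/2}/n+\lambda^C\delta$.

(b) Consider correctly specified Gaussian linear regression ($\iota=0$) or logistic regression ($\iota=1$), with centered Gaussian design and zero coefficients. If $p^{3/2}/n\to x\in(0,\infty)$, then
$$P(T\le q^\circ_\alpha)\to\Phi\Big(\Phi^{-1}(1-\alpha)+\frac{(\iota-\kappa)x}{\sqrt2}\Big).$$
If $\kappa\neq\iota$, this also holds for $x=\infty$.

Thus every multiplier law fails at $p\asymp n^{2/3}$ in at least one of two standard models.

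The number $b$ is the Bartlett correction to the mean of $T$. The proof shows that the bootstrap replaces it by $3b-\kappa\beta_1/n$. In linear regression, positively skewed weights therefore undercover. This is consistent with Table 1 of [1]: at $n=50$, $p=10$ and nominal level $0.90$, exponential weights give coverage $0.710$ and symmetric two-point weights give $0.866$.

### A correction that reaches nearly linear dimension

Put
$$J=\lceil\log n\rceil,\qquad m_j=\lfloor n/j^2\rfloor,\qquad w_j=\prod_{k\le J,\ k\ne j}\frac{m_j}{m_j-m_k}\qquad(1\le j\le J).$$
For each $j$, draw $n$ independent uniform subsets $S\subset\{1,\dots,n\}$ of size $m_j$. Let $\operatorname{av}_j$ denote the average over these subsets. Let $\hat\theta_S$ minimize $L_S=\sum_{i\in S}\ell_i$. All these minimizers exist overwhelmingly; otherwise the output may be defined arbitrarily.

Let $\bar T^\circ$ be the mean of $n$ independent bootstrap replicates. Define
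$$\hat\mu=-n\sum_j w_j\operatorname{av}_j\frac{L_S(\hat\theta)-L_S(\hat\theta_S)}{m_j},\qquad \hat q_\alpha=q^\circ_\alpha-\bar T^\circ+\hat\mu .$$

**Theorem 2.** (a) Overwhelmingly, $d^\circ(T^\circ-\bar T^\circ+\hat\mu,\ T)\le\lambda^C\delta$. Also,
$$\sup_\alpha|P(T\le\hat q_\alpha)-(1-\alpha)|\le\lambda^C\sqrt{p/n}.$$

(b) If $K$ exceeds an absolute constant, every estimator of the law of $T$ has worst-case expected Kolmogorov error at least $c\sqrt{p/n}$ over our class. This holds already for least squares.

Now let $\tau:\mathbb R^p\to\mathbb R$ extend holomorphically to the complex unit ball, with $|\nabla\tau|\le K$ there. Assume that $\nu=\nabla\tau(0)$ is a unit vector. Every nonzero linear contrast qualifies after rescaling. Define
$$\check\tau=\sum_jw_j\operatorname{av}_j\tau(\hat\theta_S),\qquad \hat\sigma^2=\nabla\tau(\hat\theta)^\top\hat H^{-1}\hat V\hat H^{-1}\nabla\tau(\hat\theta),$$
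where $\hat H=\nabla^2L(\hat\theta)/n$ and $\hat V=n^{-1}\sum_i\nabla\ell_i(\hat\theta)\nabla\ell_i(\hat\theta)^\top$.

**Theorem 3.** Overwhelmingly,
$$\Big|\sqrt n\,(\check\tau-\tau(\theta^*))+n^{-1/2}\sum_i\nu\cdot\xi_i\Big|\le\lambda^C\delta .$$
Moreover, $d\big(\sqrt n(\check\tau-\tau(\theta^*))/\hat\sigma,\ \mathcal N(0,1)\big)\le\lambda^C\delta$.

**Theorem 4.** Fix $s\ge5$. Instead of (A), assume that $\ell_i$ is $C^s$ on $\{\theta\in\mathbb R^p:|A_i\theta|<1\}$, and that on this set
$$|\nabla^k\ell_i(\theta)[v_1,\dots,v_k]|\le\prod_j|A_iv_j|\qquad(2\le k\le s).$$
Then Theorems 1–3 hold with the error bounds $\lambda^C\delta$ replaced by $\lambda^C(\delta+\sqrt n\,\delta^{s-1})$. The expansion of $\Delta$ is unchanged, and constants may depend on $s$.

So five derivatives suffice for the threshold $n^{2/3}$. With $s$ derivatives, the corrected procedures reach $p=n^{1-1/(s-1)}$ up to logarithms.

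**Scope.** Our assumptions are not nested with those of [1, 10, 11]. We do not treat fixed designs, nonsmooth losses or polynomial tails. The powers of $\log n$ are not optimized.

**Method.** Extrapolation in the sample size is an old idea [12–14]. The difficulty here is to justify it to order $\log n$ for an implicitly defined estimator in nearly linear dimension. We continue the estimator holomorphically in the weights of the observations, with uniform control of every $|A_i\theta|$. The argument uses leave-one-out estimates in the spirit of [15], concentration of the likelihood ratio as in [16], and polynomial dependence on an inverse size parameter, reminiscent of [17].

## 3. Conventions

We take $\tau(0)=0$. On $\mathbb C^p$, the product $x\cdot y$ is bilinear and $|x|$ is the Hermitian norm. A number is *negligible* if it is $O(e^{-c\lambda^3})$. Write $X\prec y$, or $X=O_\prec(y)$, if $|X|\le\lambda^Cy$ overwhelmingly. Our estimates are uniform in their indices, so any $n^C$ of them hold simultaneously.

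By (M), the $L^q$ norms of $|\xi_i|$ and $\|A_i\|$ are at most $Cq^K\sqrt p$. Markov's inequality with $q=\lambda^3$ gives $u_i\prec1$ and
$$|\xi_i|+\|A_i\|\prec\sqrt p,\qquad |\xi_i\cdot x|+|A_ix|\prec|x|\quad\text{if $x$ is independent of $Z_i$.}\tag{1}$$

We use the matrix Bernstein inequality [18] in the following form. Let $X_i$ be independent centered matrices with dimensions at most $n$ and $\|X_i\|\le B$. If $\sum EX_iX_i^\top$ and $\sum EX_i^\top X_i$ have norm at most $\sigma^2$, then $\|\sum X_i\|\prec\sigma+B$.

Restricting a variable with second moment at most $n^C$ to an overwhelming event changes its mean negligibly. For such variables we may therefore apply Bernstein's inequality with $\|X_i\|\prec B$, and pass from $\prec$ bounds to expectations. For statistics that may be undefined or nonintegrable we use
$$E_*X=E[X;\ X\text{ is defined and }|X|\le1].$$
We apply $E_*$ only to statistics that are overwhelmingly $o(1)$. On these it is linear up to negligible errors.

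**Lemma 5.** Let $X$ be a real function of at most $n$ independent variables, with $X\prec\delta$. Suppose $X-X^{(i)}\prec\delta^2/n$ for each $i$, where $X^{(i)}$ does not depend on the $i$th variable. Then $X-E_*X\prec\delta^2/\sqrt n$.

*Proof.* Set $X$ and each $X^{(i)}$ to zero wherever it is undefined or exceeds one in modulus. Let $E_i$ denote conditioning on the first $i$ variables. The martingale differences of $X$ are $(E_i-E_{i-1})(X-X^{(i)})$. Split $X-X^{(i)}$ according to whether its modulus exceeds $\lambda^C\delta^2/n$. Azuma's inequality controls the small parts. The large parts have negligible total $L^1$ norm, so Markov's inequality controls them. ∎

## 4. Estimators with complex weights

For complex $|z|\le9$ consider
$$\Psi_z(\theta)=\sum_ia_i(z)\ell_i(\theta)+\varepsilon z\,\tau(\theta),\qquad g=g(z)=\nabla\Psi_z(0).$$
We need three cases. In them $n/\lambda^3\le m\le n^5$, and all observations are i.i.d. copies of $Z_1$.

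* **(I)** There are $m$ observations, $a_i=1/m$, and $\varepsilon=\delta$.
* **(II)** There are $n$ observations, $a_i=(1+z(u_i-1))/n$, and $\varepsilon=0$.
* **(III)** There are $m$ observations of weight $z/m$ and $n^4$ further "ghost" observations of weight $(1-z)/n^4$, and $\varepsilon=0$.

Put $\|\theta\|_*=|\theta|+\max_i|A_i\theta|$. A superscript $(i)$ means that the $i$th term is deleted and the other weights are unchanged.

**Proposition 6.** Overwhelmingly, there is a holomorphic function $\theta(z)$ on $|z|<9$, real for real $z$, such that uniformly in $z$
$$\nabla\Psi_z(\theta(z))=0,\qquad|\theta(z)|\le2|g(z)|,\qquad\|\theta(z)\|_*\prec\delta .$$
Put $F(z)=\Psi_z(\theta(z))$ and $R(z)=F(z)+\frac12g\cdot g$. Then $|F|\le C|g|^2\prec\delta^2$. In case (II), and in case (I) with $m\le n$,
$$X-E_*X\prec\delta^2/\sqrt n\qquad\text{for }X=R(0),\ R(1),\ R'(0).\tag{2}$$

*Proof.* **Step 1: the Hessian.** Let $\bar a_i=\sup_z|a_i(z)|$. Then $\bar a_i\prec1/n$ and $\sum E\bar a_i\le C$. We have $0\preceq H_i\preceq A_i^\top A_i$, and (M) gives $\big\|E[\|A_i\|^2A_i^\top A_i]\big\|\le Cp$.

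The weights are affine in $z$ and satisfy $\sum Ea_i(z)=1$. Bernstein's inequality therefore gives, overwhelmingly and uniformly in $z$,
$$|g|\prec\delta,\qquad\|\nabla^2\Psi_z(0)-I\|\prec\delta,\qquad\Big\|\sum_i\bar a_iA_i^\top A_i\Big\|\le C.\tag{3}$$
Cauchy's estimates and (A) give
$$|\nabla^k\ell_i(\theta)[v_1,\dots,v_k]|\le C\prod_j|A_iv_j|\qquad(|A_i\theta|\le\tfrac12,\ 2\le k\le5).\tag{4}$$
Hence
$$\|\nabla^2\Psi_z(\theta)-I\|\le C\|\theta\|_*+O_\prec(\delta)\qquad\text{for all }\|\theta\|_*\le\tfrac12 .\tag{5}$$
By (1), the bounds (3) and (5) also hold after deleting any one term.

**Step 2: a truncated equation.** Fix a small constant $\rho$. Put $\pi_i\theta=\theta\min(1,\rho/|A_i\theta|)$, with $A_0=I$. The vector $A_i\pi_i\theta$ is the Euclidean projection of $A_i\theta$ onto a ball, so $|A_i(\pi_i\theta-\pi_i\theta')|\le|A_i(\theta-\theta')|$. Define
$$\psi_i(\theta)=\nabla\ell_i(\pi_i\theta)+H_i(\theta-\pi_i\theta),\qquad\Gamma_z(\theta)=\sum_ia_i(z)\psi_i(\theta)+\varepsilon z\nabla\tau(\pi_0\theta).$$
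By (4), for all $v,\theta,\theta'\in\mathbb C^p$,
$$|v\cdot(\psi_i(\theta)-\psi_i(\theta')-H_i(\theta-\theta'))|\le C\rho\,|A_iv|\,|A_i(\theta-\theta')|.$$
By (3) and Cauchy–Schwarz, $\mathrm{id}-\Gamma_z$ is a $\frac12$-contraction of $\mathbb C^p$ when $\rho$ is small enough. So $\Gamma_z$ has a unique zero $\theta(z)$, which is real for real $z$, and
$$|\theta(z)-x|\le2|\Gamma_z(x)|\qquad\text{for every }x.\tag{6}$$
In particular $|\theta(z)|\le2|g|$. Since $\Gamma_z$ is affine in $z$, (6) also shows that $\theta(z)$ is Lipschitz in $z$ with constant $O_\prec(\delta)$.

The same construction gives $\theta^{(i)}(z)$. Set it to zero if the contraction property fails for the deleted problem. It is then independent of $(Z_i,u_i)$.

**Step 3: the truncation is inactive.** By (1), $|A_i\theta^{(i)}|\prec\delta$ for each fixed $z$. An $n^{-3}$-net and the Lipschitz bound make this uniform in $z$. Hence
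$$|\psi_i(\theta^{(i)})|\le|\xi_i|+C\|A_i\|\,|A_i\theta^{(i)}|\prec\sqrt p .$$
Since $\Gamma_z(\theta^{(i)})=a_i\psi_i(\theta^{(i)})$, (6) gives
$$|\theta-\theta^{(i)}|\prec\sqrt p/n .\tag{7}$$
Thus $|A_i\theta|\prec\delta+p/n$ for every $i$, that is, $\|\theta\|_*\prec\delta$. By (7) and (1), also $\|\theta^{(i)}\|_*\prec\delta$.

Both points are therefore critical points of their untruncated objectives. By (5) and the implicit function theorem they are holomorphic in $z$. Taylor's formula and (5) give $|F|\le C|g|^2$.

**Step 4: concentration.** By (5) and (7), $\Psi_z(\theta)-\Psi_z(\theta^{(i)})\prec p/n^2=\delta^2/n$. Also $\ell_i(\theta^{(i)})=\xi_i\cdot\theta^{(i)}+O_\prec(\delta^2)$ and $g=g^{(i)}+a_i\xi_i$. Consequently
$$R-R^{(i)}=a_i\,\xi_i\cdot(\theta^{(i)}+g^{(i)})+O_\prec(\delta^2/n).$$
Integrating (5) along the segment from $0$ to $\theta^{(i)}$ gives $|\theta^{(i)}+g^{(i)}|\prec\delta^2$. This vector is independent of $Z_i$. So (1) and the same net give $R-R^{(i)}\prec\delta^2/n$ uniformly in $z$. Cauchy's formula gives the same bound for the derivative at $0$. Lemma 5 proves (2). ∎

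When $z$ is real, the weights are nonnegative and $\varepsilon z=0$, convexity and (5) show that $\theta(z)$ is the unique global minimizer. Apart from $H_i\succeq0$, this is the only use of convexity in the proofs of Theorems 1–3.

For a sample of size $m$, let $\hat\theta_m$ be the minimizer, $F_m$ the minimal average loss, and $\bar\xi_m$ the average score. Put
$$f(m)=E_*F_m,\qquad\gamma(m)=E_*\tau(\hat\theta_m).$$
In case (I), $R(0)=F_m+\frac12|\bar\xi_m|^2$ and $R'(0)=\delta(\tau(\hat\theta_m)+\nu\cdot\bar\xi_m)$. So for $n/\lambda^3\le m\le n$,
$$\begin{aligned}F_m&=f(m)-\tfrac12\big(|\bar\xi_m|^2-\operatorname{tr}V/m\big)+O_\prec(\delta^2/\sqrt n),\\ \tau(\hat\theta_m)&=\gamma(m)-\nu\cdot\bar\xi_m+O_\prec(\delta/\sqrt n).\end{aligned}\tag{8}$$

In case (II), $F'(0)=n^{-1}\sum(u_i-1)\ell_i(\hat\theta)$. Hence $T=-nF(0)$ and $T^\circ=n\{F(0)+F'(0)-F(1)\}$. Put $Y=n^{-1/2}\sum\xi_i$ and $Y^\circ=n^{-1/2}\sum(u_i-1)\xi_i$, so that $\sqrt n\,g=Y+zY^\circ$. Then (2) gives
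$$\begin{aligned}T&=\mu+\tfrac12(|Y|^2-\operatorname{tr}V)+O_\prec(\delta\sqrt p),\\ T^\circ&=\mu^\circ+\tfrac12(|Y^\circ|^2-\operatorname{tr}V)+O_\prec(\delta\sqrt p),\end{aligned}\tag{9}$$
where
$$\mu=\tfrac12\operatorname{tr}V-nE_*R(0),\qquad\mu^\circ=\tfrac12\operatorname{tr}V+nE_*\{R(0)+R'(0)-R(1)\}.$$
Up to a negligible error, $\mu=-nf(n)$. Thus, on the scale $\sqrt p$, the nonlinearity of the model affects only the two centers $\mu$ and $\mu^\circ$.

## 5. The bias is nearly a polynomial in $1/m$

**Proposition 7.** We have $\sum_jw_j=1$, $\max_j|w_j|\le3$, and
$$\Big|\sum_jw_jf(m_j)\Big|+\Big|\sum_jw_j\gamma(m_j)\Big|\le\lambda^Cn^{-2}.$$

*Proof.* **The weights.** The $w_j$ are the Lagrange weights for evaluation at $0$ from the nodes $1/m_j$. Hence $\sum_jw_jQ(t/m_j)=Q(0)$ for every $t$ and every polynomial $Q$ of degree less than $J$.

Without rounding in the definition of $m_j$, the modulus of $w_j$ would be
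$$\prod_{k\ne j}\frac{k^2}{|k^2-j^2|}=\frac{2(J!)^2}{(J-j)!\,(J+j)!}\le2 .$$
Rounding multiplies this by $1+O(J^4/n)$.

**Reduction.** We will construct one polynomial $Q$ of degree less than $J$ such that
$$|f(m)-Q(1/m)|\le2n^{-2}\qquad\text{for all }n/\lambda^3\le m\le n^5,$$
and a second such polynomial for $\gamma$. This suffices. Indeed, both $\sum w_jf(m_j)$ and $\sum w_jf(n^4m_j)$ then equal $Q(0)+O(Jn^{-2})$, and likewise for $\gamma$. For $m=n^4m_j$ we have $|\hat\theta_m|\le2|\bar\xi_m|\prec\sqrt{p/m}\le n^{-2}$ and $|F_m|\le C|\bar\xi_m|^2$. Hence $|f(m)|+|\gamma(m)|\le\lambda^Cn^{-2}$ at these nodes.

**Truncating a power series.** In case (III), $F(1)=F_m$, and overwhelmingly $|F(z)|\le1$ on $|z|\le8$. Writing $F(z)=\sum_kc_kz^k$, we obtain overwhelmingly
$$\Big|F_m-\sum_{k\le J}c_k\Big|\le8^{-J}\le n^{-2}.$$
We now show that each $c_k$ is a V-statistic whose kernel does not depend on $m$. A crude bound on the kernel will be enough.

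**The kernels.** Call an observation *good* if $|\xi_i|,\|A_i\|\le\sqrt n$. The ghost objective is $\Psi_0$, with critical point $\theta_0=\theta(0)$. Let $\mathcal G$ be the event that all ghosts are good, $\theta_0$ exists, $|\theta_0|\le1/n$, and $\|\nabla^2\Psi_0(\theta_0)-I\|\le\frac14$. This event is overwhelming and depends only on the ghosts. Condition on ghosts in $\mathcal G$.

Let $\mathcal B$ be the complex ball of radius $n^{-2}$ about $\theta_0$. On $\mathcal B$, every good loss is holomorphic and bounded by one, and its third derivative has norm at most $Cn^{3/2}$.

Let $\phi$ be holomorphic on $\mathcal B$ with $\|\phi\|_\infty<n^{-5}$. On the concentric closed ball of half the radius, $|\nabla\phi|\le2n^{-3}$ and $\|\nabla^2\phi\|\le C/n$. So $\theta\mapsto\theta-\nabla(\Psi_0+\phi)(\theta)$ is a $\frac12$-contraction of that smaller ball into itself. Its fixed point is a uniform limit of iterates, and is therefore holomorphic in $\phi$.

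Let $\Lambda(\phi)$ be the value of $\Psi_0+\phi$ at this fixed point. Then $\Lambda$ is holomorphic and bounded by $2$ on the ball of radius $n^{-5}$ in the Banach space $H^\infty(\mathcal B)$. By Cauchy's estimate and polarization,
$$\Lambda(\phi)=\sum_kB_k(\phi,\dots,\phi),$$
where $B_k$ is a $k$-linear form of norm at most $2(en^5)^k$. These forms depend only on the ghosts.

For the $m$ sample points put $\phi_i=\ell_i-\Psi_0$ if $Z_i$ is good, and $\phi_i=0$ otherwise. When all are good, $F(z)=\Lambda(zm^{-1}\sum\phi_i)$ for small $z$, by continuity of $\theta(z)$ and uniqueness of the fixed point. Hence overwhelmingly $c_k$ equals
$$U_{k,m}=1_{\mathcal G}\,m^{-k}\sum_{i_1,\dots,i_k\le m}B_k(\phi_{i_1},\dots,\phi_{i_k}).$$

**Taking expectations.** We always have $\sum_{k\le J}|U_{k,m}|\le e^{C\lambda^2}$, while the exceptional event has probability at most $e^{-c\lambda^3}$. Therefore
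$$\Big|f(m)-\sum_{k\le J}EU_{k,m}\Big|\le2n^{-2}.$$
Group the tuples $(i_1,\dots,i_k)$ by their pattern of equal indices. A pattern with $r$ distinct indices contributes to $EU_{k,m}$ a constant independent of $m$, multiplied by
$$m(m-1)\cdots(m-r+1)/m^k .$$
For $1\le r\le k$ this is a polynomial in $1/m$ of degree at most $k-1$. The term $k=0$ is constant. This constructs $Q$.

For $\gamma$, repeat the argument with $\tau(\theta(z))$ in place of $F(z)$, and let $\Lambda(\phi)$ be the value of $\tau$ at the fixed point. ∎

## 6. The two centers to second order

Let $M_i=\nabla^3\ell_i(0)$, $N_i=\nabla^4\ell_i(0)$, $M=EM_1$ and $N=EN_1$. Put $h_{ij}=-H_i\xi_j+\frac12M[\xi_i,\xi_j]\in\mathbb R^p$, and define
$$\begin{aligned}\beta_1&=\tfrac12E\,\xi_1^\top H_1\xi_1-\tfrac16E\,M[\xi_1,\xi_1,\xi_1],\\ \beta_2&=\tfrac12E\,M_1[\xi_1,\xi_2,\xi_2]-\tfrac18E\,N[\xi_1,\xi_1,\xi_2,\xi_2]+\tfrac12\eta,\\ \eta&=|Eh_{11}|^2+E|h_{12}|^2+E\,h_{12}\cdot h_{21}.\end{aligned}\tag{10}$$
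By (4) and (M), $M$ and $N$ have bounded operator norms. In every fixed $L^q$, $|A_1\xi_1|=O(p)$ and $|A_1\xi_2|=O(\sqrt p)$, so $|h_{12}|=O(p)$. For unit $v$ we have $|E\,v^\top H_1\xi_1|\le E|A_1v||A_1\xi_1|\le Cp$, so $|Eh_{11}|\le Cp$. It follows that $|\beta_1|+|\beta_2|\le Cp^2$.

**Proposition 8.** Up to errors $O(\lambda^Cn\delta^5)$,
$$\mu=\tfrac12\operatorname{tr}V+b,\qquad\mu^\circ=\tfrac12\operatorname{tr}V+3b-\kappa\beta_1/n .$$

*Proof.* Work in case (II). Put $\omega_i=1+z(u_i-1)$ and
$$e_2=E\omega_1^2=1+z^2,\qquad e_3=E\omega_1^3=1+3z^2+\kappa z^3 .$$
Let
$$W=\frac1n\sum\omega_iH_i-I,\quad\hat M=\frac1n\sum\omega_iM_i,\quad\hat N=\frac1n\sum\omega_iN_i,\quad y=-Wg+\tfrac12\hat M[g,g].$$
All estimates below are uniform in $z$.

By (1), $|A_ig^{(i)}|\prec\delta$ and $\|g-g^{(i)}\|_*\prec\delta^2$, so $\|g\|_*\prec\delta$. By (3) and (4), $|y|\prec\delta^2$ and $\nabla\Psi_z(-g)=y+O_\prec(\delta^3)$. Then (5) gives
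$$\theta+g=-y+O_\prec(\delta^3),\qquad F=\Psi_z(-g)-\tfrac12y\cdot y+O_\prec(\delta^5).$$
Expanding $\Psi_z(-g)$ at zero, we get
$$R=\tfrac12g\cdot Wg-\tfrac16\hat M[g,g,g]+\tfrac1{24}\hat N[g,g,g,g]-\tfrac12y\cdot y+O_\prec(\delta^5).\tag{11}$$

Write $\simeq$ for equality up to $O(\lambda^C\delta^5)$. In the $i$th summands of $\hat M$ and $\hat N$, substitute $g=g^{(i)}+\omega_i\xi_i/n$. Independence gives
$$\begin{aligned}E\,g\cdot Wg&=n^{-2}\{e_3E\,\xi_1^\top H_1\xi_1-e_2\operatorname{tr}V\},\\ E\,\hat M[g,g,g]&\simeq n^{-2}\{e_3E\,M[\xi_1,\xi_1,\xi_1]+3e_2^2E\,M_1[\xi_1,\xi_2,\xi_2]\},\\ E\,\hat N[g,g,g,g]&\simeq3n^{-2}e_2^2E\,N[\xi_1,\xi_1,\xi_2,\xi_2].\end{aligned}$$

For the term $y\cdot y$, put $y_0=-Wg+\frac12M[g,g]$ and $x=y+y_0$. Then
$$y\cdot y-y_0\cdot y_0=\frac1{2n}\sum_i(\omega_iM_i-M)[g,g,x].$$
By (1), (3) and (4), $|x|\prec\delta^2$ and $|x-x^{(i)}|\prec\delta\sqrt p/n$. Hence $\|x-x^{(i)}\|_*\prec\delta^3$ and $|A_ix^{(i)}|\prec\delta^2$. Replacing $(g,x)$ by $(g^{(i)},x^{(i)})$ in the $i$th summand thus costs $O_\prec(\delta^5)$. After the replacement the summand has mean zero. So $E\,y\cdot y\simeq E\,y_0\cdot y_0$.

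Now $y_0=n^{-2}\sum_{i,j}k_{ij}$, where $k_{ij}=\omega_i\omega_jh_{ij}+\omega_j\xi_j$. For $i\ne j$, this vector has conditional mean zero given either $(Z_i,u_i)$ or $(Z_j,u_j)$. Also $E|k_{11}|^2\le Cp^3$. Therefore
$$E\,y_0\cdot y_0\simeq n^{-2}\{Ek_{11}\cdot Ek_{11}+E\,k_{12}\cdot k_{12}+E\,k_{12}\cdot k_{21}\}=n^{-2}\{e_2^2\eta-e_2\operatorname{tr}V\}.$$

Inserting these means in (11), the terms in $\operatorname{tr}V$ cancel, and
$$E_*R(z)\simeq n^{-2}\{e_3(z)\beta_1-e_2(z)^2\beta_2\}.$$
The right side is $(\beta_1-\beta_2)/n^2$ at $z=0$ and $((4+\kappa)\beta_1-4\beta_2)/n^2$ at $z=1$. Its derivative at $0$ vanishes.

The explicit part of (11) is a polynomial in $z$. Applying Cauchy's formula to the remainder in (11), and then to the error in the mean of this polynomial, gives $E_*R'(0)\simeq0$. Substitution in the definitions of $\mu$ and $\mu^\circ$ finishes the proof. ∎

## 7. Gaussian approximation

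Let $G\sim\mathcal N(0,V)$. The density of $|G|^2$ is at most $C/\sqrt p$. For $p=2$ this follows from polar coordinates. For $p\ge3$ it follows by integrating the bound $(1+ct^2)^{-p/4}$ on the characteristic function.

Sharper Gaussian approximations than the next one are given in [3, 5]. We include a short proof of the version we need.

**Lemma 9.** Let $y_1,\dots,y_n\in\mathbb R^p$ be independent and centered, with $\|\,|y_i|\,\|_{L^q}\le(q\lambda)^C\delta$ for all $q\ge1$. Let $Y_1,Y_2$ be the sums over the two halves of the indices, and let $\Sigma=\operatorname{Cov}(Y_1+Y_2)$. Suppose
$$\|\operatorname{Cov}Y_k-V/2\|\le\lambda^C\delta\quad(k=1,2),\qquad|\operatorname{tr}(\Sigma-V)|\le\lambda^C\delta\sqrt p .$$
Then $d(|Y_1+Y_2|^2,|G|^2)\le\lambda^{C'}\delta$.

*Proof.* Suppose first that $p\le\lambda^2$. Bentkus's theorem [19] bounds the distance to $\mathcal N(0,\Sigma)$ over convex sets by $Cp^{1/4}\sum E|\Sigma^{-1/2}y_i|^3\le\lambda^C\delta$. By Pinsker's inequality, the total variation distance from $\mathcal N(0,\Sigma)$ to $\mathcal N(0,V)$ is at most $C\|\Sigma-V\|_F\le\lambda^C\delta$.

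Now let $p>\lambda^2$. Let $\varphi$ and $\varphi_0$ be the characteristic functions of $|Y_1+Y_2|^2/\sqrt p$ and $|G|^2/\sqrt p$.

*Frequencies $|t|\le\lambda$.* Replace the summands one at a time by Gaussian vectors with the same covariances. Let $X$ be the sum of the other terms, and let $y$ be either version of the current term. Then $|X|\prec\sqrt p$ and $\|\operatorname{Cov}X\|\le C$. The increment $U=(2X\cdot y+|y|^2)/\sqrt p$ satisfies $U\prec\delta$ and $EU^2\le\lambda^C/n$. Using also $E(|X\cdot y|\mid y)\le C|y|$, we get
$$E|U|^3+E\big|U^2-4(X\cdot y)^2/p\big|\le\lambda^C\delta/n .$$
Given $X$, the means of $U$ and $(X\cdot y)^2$ agree for the two versions. Expanding $e^{itU}$ to second order shows that all the replacements together cost at most $\lambda^C\delta|t|$.

Next interpolate $\Sigma_r=V+r(\Sigma-V)$. The logarithmic $r$-derivative of the Gaussian characteristic function is
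$$\frac{it}{\sqrt p}\operatorname{tr}\big[(I-2it\Sigma_r/\sqrt p)^{-1}(\Sigma-V)\big].$$
The inverse is $I+O(|t|/\sqrt p)$ in operator norm, so this is $O(\lambda^C\delta|t|)$. Thus $|\varphi(t)-\varphi_0(t)|\le\lambda^C\delta|t|$.

*Frequencies $\lambda\le|t|\le t_0:=1/(\lambda^{C_2}\delta)$.* For $|x|\le1/(\lambda^{C_1}\delta)$ with $C_1$ large, Taylor's formula gives $|Ee^{ix\cdot y_i}|\le1-\frac14E(x\cdot y_i)^2+n^{-20}$. Hence $|Ee^{ix\cdot Y_k}|\le2e^{-c|x|^2}$.

We use Götze's symmetrization [20]. Let $\tilde Y=Y_1-Y_1'$, where $Y_1'$ is an independent copy, and let $G_0$ be an independent standard Gaussian vector. Both have norm $O_\prec(\sqrt p)$. For $C_2$ large, Cauchy–Schwarz gives
$$\begin{aligned}|\varphi(t)|^2&\le E_{\tilde Y}\big|E_{Y_2}e^{2it\tilde Y\cdot Y_2/\sqrt p}\big|\le2Ee^{-ct^2|\tilde Y|^2/p}+n^{-10}\\&=2E_{G_0}\big|E_{Y_1}e^{it\sqrt{2c/p}\,G_0\cdot Y_1}\big|^2+n^{-10}\\&\le8(1+c't^2/p)^{-p/2}+2n^{-10}.\end{aligned}$$
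Since $p\ge\lambda^2$ and $t^2\ge\lambda^2$, this is $O(n^{-10})$. The same bound holds for $|\varphi_0|^2$.

Esseen's inequality bounds the Kolmogorov distance by $C\int_{|t|\le t_0}|\varphi-\varphi_0|\,dt/|t|+C/t_0$, which proves the lemma. ∎

The lemma applies directly to $Y$. It also applies to $Y^\circ$ conditionally on the data, on an overwhelming event. Indeed, Bernstein's inequality gives the two covariance conditions and
$$n^{-1}\sum|\xi_i|^2=\operatorname{tr}V+O_\prec(\delta\sqrt p).\tag{12}$$
By Markov's inequality, the exceptional event in (9) overwhelmingly has negligible conditional probability.

Put $\mathcal Q=\frac12(|G|^2-\operatorname{tr}V)$. Then (9), Lemma 9 and the density bound give
$$d(T,\ \mu+\mathcal Q)\le\lambda^C\delta,\qquad d^\circ(T^\circ,\ \mu^\circ+\mathcal Q)\prec\delta .\tag{13}$$

## 8. Proofs of the theorems

We use one elementary fact about quantiles. If a random law is within Kolmogorov distance $\epsilon$ of a fixed continuous law, its $(1-\alpha)$-quantile lies between the quantiles of the fixed law at levels $1-\alpha\pm2\epsilon$. Levels outside $(0,1)$ give trivial bounds. The bounding quantiles are nonrandom, so dependence between $T$ and the critical value causes no difficulty.

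### Theorem 1

Take $\Delta=\mu^\circ-\mu$. The first two displays of the theorem follow from (13) and Proposition 8, since $n\delta^5=\delta p^2/n$. In particular $|\Delta|\le Cp^2/n$. The density bound and the quantile fact give (a).

In the models of (b), the normalized covariate is $X\sim\mathcal N(0,I)$. The losses are
$$\tfrac12(X\cdot\theta)^2-\zeta X\cdot\theta\qquad\text{and}\qquad\log\cosh(X\cdot\theta)-\zeta X\cdot\theta .$$
Here $\zeta$ is independent of $X$. It is standard normal in the first model and a uniform sign in the second.

Both models satisfy (A) and (M) with $A=2X^\top$. In both,
$$V=I,\qquad H_i=X_iX_i^\top,\qquad M_i=0,\qquad N_i=-2\iota X_i^{\otimes4}.$$
Since $h_{ij}=\zeta_j(X_i\cdot X_j)X_i$, we get $\eta=E|X|^4=p(p+2)$. Thus
$$\beta_1=\tfrac12p(p+2),\qquad\beta_2=(\tfrac12+\tfrac\iota4)p(p+2),\qquad\Delta=(\iota-\kappa+o(1))\frac{p^2}{2n}.$$
Finally $\mathcal Q/\sqrt{p/2}$ converges in law to $\mathcal N(0,1)$. So (13) and the quantile fact give (b). ∎

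### Theorem 2(a)

Given the data, the $n$ auxiliary draws in each average are i.i.d. By Bernstein's inequality, an average of such terms of size $O_\prec(r)$ differs from its conditional mean by $O_\prec(r/\sqrt n)$.

Apply this to $|Y^\circ|^2\prec p$. By (9) and (12),
$$\bar T^\circ=\mu^\circ+O_\prec(\delta\sqrt p).$$

Next fix $m=m_j$. Each random subsample is an i.i.d. sample of size $m$, so (8) holds for all the drawn subsets simultaneously:
$$\frac{L_S(\hat\theta)-L_S(\hat\theta_S)}m=\frac{L_S(\hat\theta)}m-f(m)+\tfrac12\Big(|\bar\xi_S|^2-\frac{\operatorname{tr}V}m\Big)+O_\prec(\delta^2/\sqrt n).$$
Both $L_S(\hat\theta)/m=\bar\xi_S\cdot\hat\theta+O(\|\hat\theta\|_*^2)$ and $|\bar\xi_S|^2$ are $O_\prec(\delta^2)$. Given the data, the first has mean $F_n$. The second has mean
$$|\bar\xi_n|^2+\Big(\frac1m-\frac1n\Big)\frac{\sum_i|\xi_i-\bar\xi_n|^2}{n-1}=|\bar\xi_n|^2+\Big(\frac1m-\frac1n\Big)\operatorname{tr}V+O_\prec(\delta^2/\sqrt n),$$
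by (12). Using (8) for $F_n$, we obtain
$$\operatorname{av}_j\frac{L_S(\hat\theta)-L_S(\hat\theta_S)}{m_j}=f(n)-f(m_j)+O_\prec(\delta^2/\sqrt n).$$
Proposition 7 now gives
$$\hat\mu=-nf(n)+O_\prec(\delta\sqrt p)=\mu+O_\prec(\delta\sqrt p).$$
The claims follow from (13), the density bound and the quantile fact. ∎

### Theorem 2(b)

Use least squares with $X\sim\mathcal N(0,I)$ and an independent $\mathcal N(0,\sigma^2)$ response, where $\sigma^2\in\{1,\,1+n^{-1/2}\}$. The Kullback–Leibler divergence between the two laws of the sample is at most $1/4$. Their total variation distance is therefore less than $1/2$.

Here $T$ has the law of $\sigma^2\chi_p^2/2$. The Kolmogorov distance between its two laws is at least
$$P\Big(p-\frac p{\sqrt n+1}<\chi^2_p\le p\Big)\ge c\sqrt{p/n},$$
because the $\chi_p^2$ density is at least $c/\sqrt p$ on $[\max(p/2,\,p-\sqrt p),\,p]$. Le Cam's two-point inequality gives the result, including for randomized estimators. ∎

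### Theorem 3

Given the data, $\nu\cdot\bar\xi_S$ has mean $\nu\cdot\bar\xi_n$. It is also $O_\prec(n^{-1/2})$. Averaging the second line of (8) gives
$$\operatorname{av}_j\tau(\hat\theta_S)=\gamma(m_j)-\nu\cdot\bar\xi_n+O_\prec(\delta/\sqrt n).$$
Proposition 7 yields the linear expansion.

By (5), $\|\hat H-I\|\prec\delta$, and by Cauchy's estimate $|\nabla\tau(\hat\theta)-\nu|\prec\delta$. By (A) and (3), uniformly over unit $v$,
$$\frac1n\sum_i|v\cdot(\nabla\ell_i(\hat\theta)-\xi_i)|^2\le\|\hat\theta\|_*^2\,\frac1n\sum_i|A_iv|^2\prec\delta^2 .$$
Bernstein's inequality gives $\|n^{-1}\sum\xi_i\xi_i^\top-V\|\prec\delta$. Hence $\|\hat V-V\|\prec\delta$ and $\hat\sigma^2=\nu^\top V\nu+O_\prec(\delta)$. Since $\nu^\top V\nu\ge1/K$, the scalar Berry–Esseen theorem completes the proof. ∎

### Theorem 4

Put $\epsilon=\sqrt n\,\delta^{s-1}$. We may assume $\epsilon\le1$. Otherwise the distributional bounds are trivial, and the expansion in Theorem 3 is covered by the last paragraph below.

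Let $\tilde\ell_i$ be the Taylor polynomial of $\ell_i$ at zero of degree $s-1$. It satisfies (A) with $C_sA_i$ in place of $A_i$. Its first four derivatives at zero are those of $\ell_i$. All the preceding proofs therefore apply to $\tilde\ell_i$, with minimizers replaced by the critical points of Proposition 6.

Consider any of the full-sample, bootstrap or subsample objectives, divided by its sample size. Let $\tilde\theta$ be the critical point of its polynomial version, so that $\|\tilde\theta\|_*\prec\delta$. By Taylor's formula and (3), the gradient of the original objective at $\tilde\theta$ is $O_\prec(\delta^{s-1})$.

On a ball of radius $\lambda^C\delta^{s-1}$ about $\tilde\theta$ we have
$$\|\theta\|_*\prec\delta+\sqrt p\,\delta^{s-1}=\delta(1+\epsilon).$$
So (5), which for real $\theta$ needs only three derivatives, makes the original Hessian $I+o(1)$ on this ball. By convexity, the original minimizer exists, is unique, and equals $\tilde\theta+O_\prec(\delta^{s-1})$. Its $\|\cdot\|_*$ norm is $O_\prec(\delta)$.

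Where $\|\theta\|_*\prec\delta$, each objective has gradient $O_\prec(\delta)$ and differs from its polynomial version by $O_\prec(\delta^s)$. Thus $T$, $T^\circ$, $\bar T^\circ$ and $\hat\mu$ change by $O_\prec(n\delta^s)=O_\prec(\epsilon\sqrt p)$, and $\sqrt n\,\check\tau$ changes by $O_\prec(\epsilon)$. The estimate of $\hat\sigma$ is proved as before. The density bounds give the stated errors.

If $\epsilon>1$, apply Steps 1–3 of Proposition 6 to the original objective with fixed real weights; this too needs only three derivatives. They show directly that its minimizer has $\|\cdot\|_*$ norm $O_\prec(\delta)$. Using (5) on the segment to $\tilde\theta$ again gives distance $O_\prec(\delta^{s-1})$, and hence the expansion in Theorem 3. ∎
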